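\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbf}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\baselineskip=15.5pt

\title[Transverse parabolic geometries]{Simply connected complex manifolds
and transverse parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

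\subjclass[2020]{32M25, 53C10, 53C12, 53C56}

\keywords{Holomorphic foliation; parabolic geometry; conformal structure;
$G$-structure; Killing field; orbifold base.}


\begin{abstract}
For holomorphic foliations on compact simply connected complex manifolds, we
prove that every transverse holomorphic Cartan geometry modeled on a flag
manifold is flat. The geometry may be singular in codimension two, and the
manifold need not be K\"ahler. We deduce that a compact simply connected complex
manifold of dimension at least three with a holomorphic conformal structure is a
quadric. We also extend the theorem of Hwang and Mok on irreducible
$G$-structures to all compact complex manifolds with finite fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic Cartan geometry is called \emph{parabolic} when its model is a flag
manifold $G/P$, with $G$ a connected complex semisimple group and $P$ a parabolic
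subgroup. Conformal structures, Grassmannian structures, projective connections,
systems of second order differential equations and generic plane fields in
dimension five all give examples \cite{CS}. Each of these can also be placed
transversally to a holomorphic foliation. Foliations on compact manifolds usually
have singularities, so we let a transverse geometry be undefined in codimension
two (see Definition \ref{def}). We consider the following:

\begin{question}\label{q}
Is every transverse holomorphic parabolic geometry on a compact simply connected
complex manifold flat?
\end{question}

Biswas and Dumitrescu obtained a positive answer, for arbitrary models, on
rationally connected manifolds and on simply connected K\"ahler Calabi--Yau
manifolds \cite{BD2}.

For the foliation by points, Question \ref{q} is the parabolic case of a
conjecture of Dumitrescu and McKay \cite{DM}. It contains the problem, recorded
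as open in \cite{BDM}, of whether the quadric is the only compact simply connected
complex manifold with a holomorphic conformal structure. That problem was solved
for K\"ahler--Einstein manifolds in \cite{KO}, and for uniruled projective
manifolds in \cite{HM}. Among non-K\"ahler manifolds, those of algebraic dimension
zero were excluded in \cite{DM,BDM}. In Fujiki's class $\mathcal C$, a simply
connected manifold with a parabolic geometry is known to be projective
\cite[Theorem 4.3]{BD1}.

We answer Question \ref{q} in general.

\begin{theorem}\label{main}
Let $X$ be a compact simply connected complex manifold. Let $\cF$ be a holomorphic
foliation, defined outside an analytic subset of codimension at least two, with a
transverse holomorphic Cartan geometry modeled on a flag manifold $G/P$. Then the
geometry is flat, and $\cF$ is the foliation by the fibers of a meromorphic map
$X\dashrightarrow G/P$.
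\end{theorem}

The Cartan connection is not assumed to be normal or regular. Linear projections
between projective spaces are examples with singularities. The elliptic fibration
of a Calabi--Eckmann manifold over a product of projective spaces is an example
outside class $\mathcal C$.

For the foliation by points, Theorem \ref{main} gives the following:

\medskip
\noindent
Theorem \ref{model}. \emph{A compact connected complex manifold with finite
fundamental group which carries a holomorphic parabolic geometry is isomorphic to
the model $G/P$, with its flat geometry.}
\medskip

Hwang and Mok proved that a uniruled projective manifold whose structure group
reduces to a proper connected irreducible subgroup of ${\rm GL}(n,\mathbb C)$ is
Hermitian symmetric \cite{HM}. We can replace their hypothesis by a topological
one. Volume forms and symplectic forms must then be set aside, because of
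Calabi--Yau and hyperk\"ahler manifolds.

\begin{corollary}\label{cor1}
Let $X$ be a compact connected complex $n$-manifold with finite fundamental group.
Let $H\subset{\rm GL}(n,\mathbb C)$ be a connected complex Lie subgroup acting
irreducibly, different from ${\rm GL}$, ${\rm SL}$, ${\rm Sp}$ and
$\mathbb C^*\cdot{\rm Sp}$. If $X$ has a holomorphic $H$-structure, then $X$ is an
irreducible compact Hermitian symmetric space of rank at least two, with its
standard structure.
\end{corollary}

\begin{corollary}\label{cor2}
Let $X$ be a compact connected complex manifold of dimension $n\geq3$ with finite
fundamental group.
\begin{enumerate}
\item If $X$ has a holomorphic conformal structure, then $X$ is a quadric.
\item If $TX$ is the tensor product of two holomorphic vector bundles of rank at
least two, then $X$ is a Grassmannian.
\item If $n=5$ and $X$ has a holomorphic distribution with growth vector $(2,3,5)$
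at every point, then $X$ is a quadric with its $G_2$-invariant distribution.
\end{enumerate}
\end{corollary}

The proof starts from the main idea of \cite[Theorem 2.4]{BD1}, which builds on
\cite{Gr,Du}. Differential invariants are meromorphic functions, and local Killing
fields are transitive on their general level sets. On a simply connected manifold
these fields are global, so they can be added to the structure, and the remaining
symmetries form an abelian algebra. In \cite{BD1} this algebra is then controlled
by Fujiki's theory of automorphism groups, which is unavailable here. We study
instead its space of orbits $B$, which is a projective variety whatever $X$ is.

Section \ref{s2} constructs $B$. In Section \ref{s3} we show that, for a
counterexample of minimal codimension, $B$ is an orbifold of general type. This
induction is the reason why foliations are needed even for the corollaries. In
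Section \ref{s4} we uniformize $B$ by a bounded symmetric domain. In Section
\ref{s5} we lift the map $X\dashrightarrow B$ to that domain, which is absurd.

\section{Transverse geometries and symmetries}\label{s2}

Until Theorem \ref{main} is proved, $X$ is a compact connected simply connected
complex manifold. An open subset is \emph{big} if it is obtained from $X$ by
removing, finitely many times in succession, a closed analytic subset of
codimension at least two. A big open subset is simply connected. Holomorphic,
meromorphic and plurisubharmonic functions on it extend to $X$, and so do
divisors. We write $X^\circ$ for a big open subset, and shrink it when necessary.
In particular, saturated subsheaves are treated as subbundles.

Let $S=G/P$ be a flag manifold. Consider a holomorphic principal $G$-bundle $E_G$
on $X^\circ$, with a holomorphic connection $\nabla$ of curvature $\kappa$, and a
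holomorphic section $\sigma$ of $E_G/P$. The section defines a reduction $E_P$.
The vector bundles associated to $E_P$ and to algebraic $P$-modules are called
\emph{natural}. We use bold letters for associated bundles; thus
$\mb g={\rm ad}(E_G)$ and $\mb p={\rm ad}(E_P)$. Put $N=\mb g/\mb p$. The Killing
form $\langle\,,\rangle$ identifies $N^*$ with $\mb p^\perp\subset\mb g$. The
covariant derivative of $\sigma$ is a homomorphism $D\sigma:TX^\circ\to N$.

\begin{definition}[{compare \cite{BD2}}]\label{def}
The triple $(E_G,\nabla,\sigma)$ is a \emph{transverse geometry} with model $S$ if
$D\sigma$ is surjective and $i_u\kappa=0$ for all $u$ in $\cF=\ker D\sigma$.
\end{definition}

Let $\omega$ be the restriction of the connection form to $E_P$. The two
conditions say that $\ker\omega$ is a foliation lifting $\cF$, and that $\omega$
is locally pulled back from a Cartan connection on the leaf space of $\cF$.
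Objects which are locally pulled back from that leaf space are called
\emph{basic}. If $\kappa=0$, then $(E_G,\nabla)$ is trivial and $\sigma$ is a
submersion $X^\circ\to S$.

\begin{lemma}\label{flat}
Let $g:X^\circ\to S$ be a holomorphic submersion. Let $E$ be a vector bundle on
$X^\circ$ with a holomorphic connection whose curvature $\rho$ satisfies
$i_u\rho=0$ for $u\in\ker dg$. Then $\rho=0$.
\end{lemma}

\begin{proof}
First, $g^*\Omega^2_S$ has no nonzero section. Indeed, the values of a section on
pairs of fundamental vector fields are constant. They define an alternating form
on $\mf g$ whose kernel contains the isotropy algebras of all points of the open
set $g(X^\circ)$, and these algebras span $\mf g$.

Let $E'\subset\End E$ be the subsheaf generated by the global sections which are
parallel along $\ker dg$. The derivative of such a section along a fundamental
vector field of $S$ is well defined, and is a section of the same kind. So $E'$ is
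preserved by the connection, and is therefore a subbundle. By the first paragraph
$\det E'$ is flat, hence trivial. Thus global sections forming a basis of $E'$ at
one point form a frame. By the Bianchi identity, $\rho$ takes values in $E'$. Its
coefficients in the frame are sections of $g^*\Omega^2_S$, so they vanish.
\end{proof}

A basic section $a$ of $\mb g$ corresponds, through $\omega$, to a $P$-invariant
vector field $Y_a$ on the local leaf spaces of $\ker\omega$. Denote by $\bar a$
its image in $N$. The definition of the curvature gives
\begin{equation}\label{bracket}
\omega([Y_a,Y_{a'}])=\nabla_{\bar a}a'-\nabla_{\bar a'}a-[a,a']
-\kappa(\bar a,\bar a').
\end{equation}
We call $a$ a \emph{Killing field} if $Y_a$ preserves $\omega$, that is, if
\begin{equation}\label{killing}
\nabla a+i_{\bar a}\kappa=0.
\end{equation}

Let $\mf a$ be the space of Killing fields on $X^\circ$ which annihilate all
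global basic holomorphic sections of all natural bundles. It is abelian, because
Killing fields are themselves such sections. A basic object preserved by $\mf a$
is called \emph{invariant}. Let $V\subset N$ be the subbundle generically spanned
by $\mf a$, and put
$$T=N/V,\qquad b=\rk T,\qquad \cG=\ker(TX^\circ\to T).$$
Let $k$ be the field of invariant meromorphic functions. We say that $h\in k$ is a
\emph{ratio} if $s'=hs$ for two nonzero basic holomorphic sections $s,s'$ of a
natural bundle.

The next statement is the transverse form of the argument of \cite{Du} and
\cite[Theorem 2.4]{BD1}.

\begin{proposition}\label{sym}
There are ratios $h_1,\dots,h_b\in k$ whose differentials form a meromorphic frame
of $T^*$.
\end{proposition}

\begin{proof}
View a basic section $s$ of a natural bundle as an equivariant map $E_P\to W$, and
write $ds=\delta s\circ\omega$. Then $\delta s$ is again a basic section of a
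natural bundle. Choose $s$ so that $\delta s:\mb g\to\mb W$ has the largest
possible generic rank, and let $\mathcal A$ be its kernel. Taking direct sums, we
see that $\mathcal A\subset\ker\delta s'$ for every $s'$.

On a local leaf space of $\ker\omega$, the components of all these sections form a
family of functions. It contains the structure functions of the parallelism
$\omega$, and it is stable under differentiation along the constant vector fields.
By Cartan's theorem on parallelisms \cite[Chapter VII, \S4]{St}, at a general
point every vector annihilating these functions is the value of a germ of vector
field preserving $\omega$ and all the functions. So $\mathcal A$ is generically
spanned by local solutions of \eqref{killing}. The left side of \eqref{killing} is
a holomorphic connection on $\mb g$, and $\mathcal A$ is therefore a flat
subbundle for it. As $X^\circ$ is simply connected,
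$\mathcal A=\mf a\otimes\mathcal O$.

Let $Z\subset W$ be the Zariski closure of $s(E_P)$. By Rosenlicht's theorem
\cite{Ro}, the differentials of the $P$-invariant rational functions $h$ on $Z$
cut out the tangent spaces of the general $P$-orbits. Each $h\circ s$ descends to
an element of $k$. At a general point, a vector $\bar a\in N$ annihilates all of
them if and only if $\delta s(a)\in\delta s(\mb p)$, that is, if and only if
$\bar a\in V$.

Finally, the ideal $\{\phi\in\mathbb C[Z]: h\phi\in\mathbb C[Z]\}$ contains a
nonzero finite dimensional $P$-module $M$. The maps $\phi\mapsto\phi\circ s$ and
$\phi\mapsto(h\phi)\circ s$ are basic sections of $\mb M^*$, so $h\circ s$ is a
ratio when $h\neq0$.
\end{proof}

Thus $k$ has transcendence degree $b$. It is algebraically closed in the field of
meromorphic functions of $X$, and it is finitely generated because that field is.
For a projective model $B$ of $k$ we get a meromorphic map
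$f:X\dashrightarrow B$, and $\cG$ is the foliation by its fibers. A prime divisor
of $X$ is \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise.
Vertical divisors are unions of leaves of $\cG$.

\section{Slopes and the space of orbits}\label{s3}

Assume that Theorem \ref{main} fails for $X$. \emph{We fix a non-flat transverse
geometry on a big open subset of $X$ with $\dim S$ minimal.} By Lemma \ref{flat},
it remains non-flat after dividing $G$ by the kernel of its action on $S$. So we
assume that this action is faithful. The aim of this section is Proposition
\ref{general}.

An \emph{invariant bundle} is a quotient of two nested invariant subbundles of a
natural bundle, on some big open subset. A \emph{morphism} is an invariant
holomorphic homomorphism. If $E_P$ has an invariant reduction to an algebraic
subgroup $R$, the bundles associated to $R$-modules are invariant bundles, since
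every $R$-module is a subquotient of a $P$-module.

The determinant of an invariant bundle has a nonzero invariant meromorphic
section. To see this, note that the kernel of $P$ on $\mf g/\mf p$ is unipotent.
So every irreducible $P$-module is a subquotient of a tensor product of copies of
$\mf g/\mf p$ and its dual. The corresponding tensor bundles are filtered by
tensor bundles in $V$ and $T$, which have invariant meromorphic frames. In such a
frame, an invariant subbundle is defined over $k$. The assertion follows.

A \emph{weight} is a family of real numbers $w_D\geq0$, indexed by the prime
divisors of $X$, such that $\sum w_D\ord_Dh=0$ for all $h\in k^*$. It defines a
degree
$$\deg E=\sum_D w_D\ord_D(s),$$
where $s$ is any nonzero invariant meromorphic section of $\det E$. The degree is
additive, and it does not decrease under a morphism which is generically an
isomorphism. So we have slopes $\mu$, semistability with respect to invariant
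subbundles, and Harder--Narasimhan filtrations $E^{\geq\mu}$ \cite{An}. There is
no nonzero morphism $E\to E'$ when $\mu_{\min}(E)>\mu_{\max}(E')$. Since $V$ is
generically spanned by invariant holomorphic sections,
\begin{equation}\label{Vpos}
\mu_{\min}(V)\geq0\quad\text{for every weight.}
\end{equation}

\begin{lemma}\label{tensor}
The tensor product of two semistable invariant bundles is semistable.
\end{lemma}

\begin{proof}
This is the argument of Ramanan and Ramanathan \cite{RR}. Let $E_1,E_2$ be
semistable of ranks $n_1,n_2$, and let $F\subset E_1\otimes E_2$ be invariant of
rank $r$. In local frames, $\det F$ is a point of
$\mathbb P(\bigwedge^r(\mathbb C^{n_1}\otimes\mathbb C^{n_2}))$. Suppose that this
point is generically semistable for ${\rm SL}_{n_1}\times{\rm SL}_{n_2}$. Then an
invariant polynomial of degree $d>0$ gives a nonzero morphism
$(\det F)^d\to\bigotimes_i(\det E_i)^{dr/n_i}$.

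Otherwise, Kempf's optimal one-parameter subgroup defines, at the general point,
decreasing filtrations of the $E_i$ with $\sum_jj\rk\gr^jE_i=0$. They are unique
and vary algebraically on a stratum of the unstable locus. Hence they are
filtrations by invariant subbundles on a big open subset. By
\cite[Proposition 1.12]{RR}, a polynomial in the initial term of $\det F$ gives a
nonzero morphism
$$(\det F)^d\longrightarrow\bigotimes_{i,j}(\det\gr^jE_i)^{dr/n_i+cj},
\qquad d,c>0.$$
Semistability of $E_i$ gives $\sum_jj\deg\gr^jE_i\leq0$. In both cases
$\mu(F)\leq\mu(E_1)+\mu(E_2)$.
\end{proof}

Consequently, the Harder--Narasimhan filtrations of the bundles associated to
$G$-modules are compatible with tensor products. As for bundles on curves, they
come from a reduction of $E_G$ to a parabolic subgroup $Q=L\ltimes U$ (see
\cite[\S10]{AB} and \cite[IV.2]{Sa}). More precisely, the filtration of $\mb g$ is
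the one by the eigenvalues of a central element $\eta$ of $\mf l$, and
$$\mb q=\mb g^{\geq0},\qquad \mb u=\mb g^{>0}.$$

\begin{lemma}\label{roots}
Let $P'$ be a parabolic subgroup of a connected reductive group $L'$. Consider a
$P'$-bundle induced from an invariant reduction of $E_P$. If $\mb l'/\mb p'$ is
semistable of degree zero, then each composition factor of the $P'$-module
$\mf l'/\mf p'$ gives a bundle of degree zero.
\end{lemma}

\begin{proof}
Choose a Borel subgroup in $P'$. For a simple root $\beta$ outside the Levi
factor, the root space of $-\beta$ generates an irreducible submodule of
$\mf l'/\mf p'$. Let $\mu_\beta\leq0$ be the slope of the associated subbundle.
Modulo roots of the Levi factor, the weights of a composition factor all equal one
sum $-\sum n_\beta\beta$ with $n_\beta\geq0$. Comparing determinants, its slope is
$\sum n_\beta\mu_\beta$. The total degree is zero, so every $\mu_\beta$ is zero.
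\end{proof}

The proof of the next proposition combines the parallelism argument of
\cite[Section 4]{BDM} with an induction on $\dim S$. Its second half is an
analogue of the dropping theorem of \cite{BM}.

\begin{proposition}\label{semistable}
If $\mu_{\min}(N)\geq0$ for some weight, then all natural bundles are semistable
of degree zero for that weight.
\end{proposition}

\begin{proof}
The second fundamental form $N\otimes\mb q\to\mb g/\mb q$ vanishes by comparison
of slopes. So $\nabla$ preserves the reduction to $Q$.

Assume, by contradiction, that $\mb u\neq0$. Let $O\subset S$ be the open
$Q$-orbit. Then $S'=O/U$ is a flag manifold of $L$, possibly a point. We have
$\dim S'<\dim S$, since $U$ acts nontrivially. The rational map
$\tau:S\dashrightarrow S'$ is holomorphic outside a $Q$-stable subset $Z$ of
codimension at least two. It is a submersion there, being equivariant with
homogeneous target. As $D\sigma$ is surjective, $\sigma$ is transverse to the
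$Q$-orbits in any local trivialization of the $Q$-bundle. Hence $\sigma$
generically lies in $O$, and $\sigma^{-1}(Z)$ has codimension at least two.

So $\sigma'=\tau\circ\sigma$ is defined on a big open subset, and $D\sigma'$ is
surjective. Its kernel $\cF'$ contains $\cF$, and $\cF'/\cF$ is generically the
image of $\mb u$ in $N$. The morphism $\mb u\to N^*\otimes(\mb q/\mb u)$ given by
contraction with $\kappa$ vanishes by comparison of slopes. Thus $\cF'$
annihilates the curvature of the induced $L$-bundle, and we obtain a transverse
geometry with model $S'$. It is flat by minimality, so $\cF'$ is defined by a
submersion to $S'$. By Lemma \ref{flat}, the connection on $\det\mb u$ is flat. A
parallel trivialization of $\det\mb u$ is a basic section of $\bigwedge\mb g$,
hence it is invariant. This gives $\deg\mb u=0$: a contradiction. Therefore
$\mb g$ is semistable of degree zero.

Now let $N_+=N^{>0}$, and let $\mb p_+\subset\mb g$ be its inverse image. Both
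$\mb g/\mb p_+=N/N_+$ and $\mb p_+$ are semistable of degree zero. So the three
morphisms
$$N_+\to N^*\otimes\mb g,\qquad N_+\otimes\mb p_+\to\mb g/\mb p_+,\qquad
\textstyle\bigwedge^2N_+\to N/N_+$$
given by $\kappa$, by $\nabla$ and by the Lie bracket of vector fields all vanish.
By \eqref{bracket}, $\mb p_+$ is a bundle of subalgebras containing $\mb p$. It is
thus associated to a parabolic subgroup $P_+\supset P$. Since $N_+$ annihilates
$\kappa$, the same connection defines a non-flat transverse geometry with model
$G/P_+$. By minimality $N_+=0$.

So $N$ is semistable of degree zero. By Lemma \ref{roots} and Lemma \ref{tensor},
the bundles associated to tensor products of composition factors of $\mf g/\mf p$
and of their duals are semistable of degree zero. Every irreducible $P$-module is
a direct summand of such a product, which completes the proof.
\end{proof}

We now use Campana's orbifold base \cite{Ca}.

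\begin{proposition}\label{general}
We have $b>0$. There is a projective klt pair $(B,\Delta)$ with function field
$k$, where $\Delta=\sum(1-1/m_\Gamma)\Gamma$ for integers $m_\Gamma\geq1$, such
that:
\begin{enumerate}
\item $K_B+\Delta$ is ample;
\item a prime divisor of $X$ dominating a prime divisor $\Gamma\subset B$ has
multiplicity at least $m_\Gamma$ in $f^*\Gamma$;
\item every $\Gamma$ is dominated by a prime divisor $D_\Gamma\subset X$ of
multiplicity exactly $m_\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $b=0$, take $w_D=1$ for all $D$. By \eqref{Vpos} and Proposition
\ref{semistable} we have $\deg N=0$. So elements of $\mf a$ which form a frame of
$N$ at one point do so everywhere. They commute, hence the dual $1$-forms are
closed. This is impossible on $X$.

By flattening \cite{Hi} and resolution, there are a smooth projective model $B'$
of $k$ and a smooth modification $\pi:X'\to X$ with the following properties. The
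map $f':X'\to B'$ is holomorphic, it is a submersion outside the inverse image of
a simple normal crossing divisor, and every vertical divisor of $X$ dominates a
divisor of $B'$. For a prime divisor $\Gamma\subset B'$, let $m_\Gamma$ be the
least multiplicity of a component of $f'^*\Gamma$ dominating $\Gamma$. Let
$D'_\Gamma$ be a component attaining it. Put
$\Delta'=\sum(1-1/m_\Gamma)\Gamma$.

\smallskip
\emph{Step 1.} Assume that $K_{B'}+\Delta'$ is not big. We find a
$\mathbb Q$-factorial birational contraction $(B'',\Delta'')$ of $(B',\Delta')$
and a nonzero movable curve class $\alpha$ on $B''$, such that every subsheaf of
the orbifold cotangent sheaf $\Omega^1(B'',\Delta'')$ has $\alpha$-degree at most
zero.

If $K_{B'}+\Delta'$ is pseudoeffective, take $B''=B'$. By \cite{BDPP}, there is a
nonzero movable class with $(K_{B'}+\Delta')\cdot\alpha=0$. For a smooth log
canonical pair with pseudoeffective log canonical class, all quotients of the
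orbifold cotangent sheaf have nonnegative degree on movable classes
\cite[Theorem 1.3]{CP}. So $\alpha$ has the required property.

Otherwise, the minimal model program ends with a Mori fiber space
$(B'',\Delta'')$ \cite{BCHM}. Let $F$ be its general fiber, and put
$\alpha=A^{\dim F-1}\cdot F$ with $A$ ample. In codimension one,
$\Omega^1(B'',\Delta'')|_F$ is an extension of $\Omega^1(F,\Delta''|_F)$ by a
trivial sheaf. Ou's theorem \cite[Theorem 1.6]{Ou} says that the orbifold tangent
sheaf of a $\mathbb Q$-factorial log canonical pair with nef anti-log-canonical
class is generically nef. Apply it to a small $\mathbb Q$-factorialization of $F$,
with polarizations tending to the pull-back of $A$. This gives the required
property again.

\smallskip
\emph{Step 2.} Define
$$w_D=\sum_{\Gamma\subset B''}\frac{\alpha\cdot\Gamma}{m_\Gamma}\,
\ord_{D'_\Gamma}(\pi^*D).$$
This is a weight, because $\sum w_D\ord_Dh=\alpha\cdot{\rm div}(h)=0$. An
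invariant subbundle $E\subset T^*$ is given by a $k$-subspace of
$\Omega^1_{k/\mathbb C}$. Let $\xi$ be the exterior product of a basis of it.
Holomorphic forms pull back to holomorphic forms under $\pi$, so
$$\deg E=\sum_Dw_D\ord_D(f^*\xi)\leq
\sum_\Gamma\frac{\alpha\cdot\Gamma}{m_\Gamma}\ord_{D'_\Gamma}(f'^*\xi).$$
Near a general point of $D'_\Gamma$, the map $f'$ lifts to a submersion to the
orbifold chart. So the right side is the $\alpha$-degree of the corresponding
saturated subsheaf of $\Omega^1(B'',\Delta'')$, and it is at most zero. With
\eqref{Vpos}, this gives $\mu_{\min}(N)\geq0$.

By Proposition \ref{semistable}, a nonzero basic holomorphic section of a natural
bundle does not vanish along any $D$ with $w_D>0$. Hence the ratios $h_i$ of
Proposition \ref{sym} have no pole along these divisors. The pull-back of the
polar divisor of $h_i$ on $X$ dominates its polar divisor on $X'$. It follows that
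the polar divisor of $h_i$ on $B''$ has $\alpha$-degree zero. But the sum of these
$b$ polar divisors is big: a contradiction. So $K_{B'}+\Delta'$ is big.

\smallskip
\emph{Step 3.} Let $(B,\Delta)$ be the canonical model of $(B',\Delta')$
\cite{BCHM}. It satisfies (1) and (2). Suppose that (3) fails for $\Gamma$, which
we view as a divisor of $B'$. Take a small rational $\epsilon>0$ and a section
$\xi$ of $l(K_{B'}+\Delta'+\epsilon\Gamma)$, with $l$ divisible enough. Along a
divisor of $X$ with multiplicity $e>m_\Gamma$ over $\Gamma$, the order of $f^*\xi$
is at least $l(e/m_\Gamma-1-e\epsilon)\geq0$. Along the other divisors of $X$ it
is nonnegative as well. So $f^*\xi$ is a holomorphic covariant tensor on $X$,
hence on $X'$. Looking at $D'_\Gamma$, we see that $\xi$ is a section of
$l(K_{B'}+\Delta')$. Thus $\Gamma$ lies in the stable base locus of
$K_{B'}+\Delta'+\epsilon\Gamma$.

On the other hand, $\Gamma$ is not contracted on the canonical model. So
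$K_{B'}+\Delta'\sim_{\mathbb Q}A+E$, with $A$ ample and $E$ an effective divisor
not containing $\Gamma$. As $A+\epsilon\Gamma$ is ample for small $\epsilon$, this
is a contradiction.
\end{proof}

\section{General type and uniformization}\label{s4}

In this section we prove that $(B,\Delta)$ is a quotient of a bounded symmetric
domain. From now on we use the weight which vanishes outside the $D_\Gamma$ and
satisfies
$$w_{D_\Gamma}=c\,(K_B+\Delta)^{b-1}\cdot\Gamma/m_\Gamma,\qquad c>0.$$
Near a general point of $D_\Gamma$, the bundle $T$ is the pull-back of the
orbifold tangent bundle of $(B,\Delta)$. The orbifold tangent sheaf of a log
canonical pair with nef and big log canonical class is semistable with respect to
that class \cite[Theorem C]{GT}. So $T$ is semistable, and we choose $c$ so that
$$\mu(T)=-1.$$

Let $B^{\rm orb}$ be the locus where $(B,\Delta)$ is a smooth orbifold. Its
complement has codimension at least three \cite[Section 2]{CGG}. A rational tensor
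on $B$ is called \emph{regular} if it is holomorphic in the charts of
$B^{\rm orb}$. By Hartogs' theorem, regular tensors are the same as invariant
meromorphic tensors on $T$ with no pole along the $D_\Gamma$.

We need a Bochner principle. For $\Delta=0$ see \cite[Section 3]{GP2}. The proof
below follows the method of \cite{Gu,GT}.

\begin{lemma}\label{bochner}
On a nonempty Zariski open subset of $B$ there is a K\"ahler metric $\varpi$, with
$\Ric\varpi=-\varpi$, for which every regular tensor with as many covariant as
contravariant indices is parallel. In particular, the regular endomorphisms of $T$
commute, and they are diagonalizable with constant eigenvalues.
\end{lemma}

\begin{proof}
Take a log resolution $p:Y\to B$, and give the exceptional divisors large orbifold
multiplicities. Then $Y$ is a smooth orbifold with $K_Y=p^*(K_B+\Delta)+E$, where
$E$ is effective and exceptional. Let $s$ be the canonical section of an integral
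multiple $lE$, with a metric of curvature $l\Theta$. Let $\chi\geq0$ be a smooth
form in the class of $p^*(K_B+\Delta)$. Fix an orbifold K\"ahler form $\varpi_*$
and an orbifold volume form $dV$ with Ricci form $-\chi-\Theta$. For $0<t\leq1$,
the Aubin--Yau theorem gives orbifold K\"ahler metrics
$$\varpi_t=\chi+t\varpi_*+dd^c\varphi_t,\qquad
\varpi_t^b=e^{\varphi_t}(|s|^2+t)^{1/l}\,dV.$$
With $\epsilon_t=t/(|s|^2+t)$, we have
$$\Ric\varpi_t+\varpi_t=t\varpi_*-\Theta_t,\qquad
\Theta_t=\Theta+\tfrac1l\,dd^c\log(|s|^2+t)\geq-C\epsilon_t\varpi_*.$$

We use the two standard estimates for such degenerating equations \cite{EGZ,DP}.
The $\varphi_t$ are uniformly bounded; this is proved on the underlying manifold,
where the densities are bounded in $L^{1+\delta}$ for some $\delta>0$. A
subsequence of $\varpi_t$ converges smoothly, on compact subsets of a Zariski open
set, to a metric $\varpi$ with $\Ric\varpi=-\varpi$. This rests on the Laplacian
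estimate, a maximum principle argument which is valid on orbifolds.

By the Chern--Levine--Nirenberg inequality, the integrals of $\log|s|^2$ against
$\varpi_*\wedge\varpi_t^{b-1}$ are uniformly bounded. Hence
$\int\epsilon_t\,\varpi_*\wedge\varpi_t^{b-1}\to0$. Also
$\int\Theta_t\wedge\varpi_t^{b-1}\to0$, because $E$ is exceptional. So
$\Ric\varpi_t+\varpi_t$ is a difference of two semipositive forms whose masses
tend to zero, and
\begin{equation}\label{ric}
\int_Y|\Ric\varpi_t+\varpi_t|_{\varpi_t}\,\varpi_t^b\longrightarrow0.
\end{equation}

Let $\phi$ be a regular section of
$\mathcal T=T_Y^{\otimes j}\otimes\Omega_Y^{\otimes j}$. The saturated line
subsheaf of $\mathcal O\oplus\mathcal T$ spanned by $(1,\phi)$ is
$\mathcal O(-E')$, where the polar divisor $E'$ is exceptional. So its
$\varpi_t$-degree tends to zero. The identity acts trivially on $\mathcal T$, so
the mean curvature of $\mathcal T$ is bounded by a multiple of
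$|\Ric\varpi_t+\varpi_t|$. By \eqref{ric} and the Chern--Weil formula, the second
fundamental form of this line subsheaf tends to zero in $L^2$. Therefore the line
is parallel for $\varpi$, and so is $\phi$.

Finally, $\varpi$ has no flat local de Rham factor. So a parallel endomorphism is
scalar on each irreducible factor.
\end{proof}

Let $\psi$ be the section of $E_G/Q$ defined by the Harder--Narasimhan filtration
of $\mb g$ for our weight.

\begin{lemma}\label{theta}
The derivative $D\psi$ vanishes on $\cG$ and defines a morphism
$\theta:T\to\mb g^{\geq-1}/\mb q$. On a big open subset, $(\sigma,\psi)$ lies in a
single $G$-orbit of $G/P\times G/Q$, we have $T=\mb g/(\mb p+\mb q)$, and $\theta$
is a right inverse of the projection $\mb g/\mb q\to T$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{Vpos} and $\mu(T)=-1$. Slopes also show
that $\mf a$ consists of sections of $\mb q$, and that $\mb q\to T$ is zero. So
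$\mb q$ maps to $V$, and this map is generically onto. We check that it is onto at
the general point of each prime divisor $D$.

If $D$ is horizontal, use the auxiliary weight equal to $1$ on $D$ and $0$
elsewhere. All quotients of $T$ have degree zero for it, since $f$ is a submersion
at the general point of $D$. Proposition \ref{semistable} gives $\deg V=0$. So
$\mf a$ spans $V$ at the general point of $D$.

For vertical $D$ we use the following remark. If $(\sigma,\psi)$ stays in one
$G$-orbit along a curve with tangent vector $u$, then there is $a\in\mb g$ with
\begin{equation}\label{orbit}
D\sigma(u)=a\bmod\mb p,\qquad D\psi(u)=a\bmod\mb q.
\end{equation}
There are finitely many orbits, so this applies to all vectors tangent to $D$ at a
general point. For $u\in\cG$ we get $a\in\mb q$, as required.

On the big open subset where $\mb q\to V$ is onto, the orbit of $(\sigma,\psi)$
has constant dimension. It lies in the closure of the generic orbit, so it equals
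that orbit. The last assertion now follows from \eqref{orbit}.
\end{proof}

\begin{proposition}\label{split}
On a big open subset there is an invariant decomposition $T=\bigoplus T_\lambda$,
with projections $p_\lambda$, such that each $T_\lambda$ of rank at least two
carries an invariant holomorphic structure of one of the following kinds.
\begin{enumerate}
\item[(I)] A reduction to the linear isotropy group of an irreducible compact
Hermitian symmetric space of rank at least two.
\item[(II)] Local connections, extending the Bott connection along $\cG$, which
are well defined modulo the tensors
\begin{equation}\label{amb}
(u,v)\longmapsto\xi'(u)\,v+\xi(v)\,p_\lambda u,\qquad
\xi'\in T^*,\ \ \xi\in T_\lambda^*.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Call an invariant bundle \emph{framed} if it has an invariant meromorphic frame
which is a holomorphic frame at the general point of every $D_\Gamma$. A bundle of
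degree zero, generically spanned by invariant sections with no pole along the
$D_\Gamma$, is framed. Hence duals, tensor products, and degree zero quotients and
subbundles of framed bundles are framed. The image of a morphism from a framed
bundle to $\End T$ is generically spanned by regular endomorphisms.

\smallskip
\emph{Step 1.} By Lemma \ref{theta}, after conjugating $Q$, the pair
$(\sigma,\psi)$ reduces $E_P$ to $R=P\cap Q$. Choose a maximal torus in $R$, and
take $L$ containing it. The roots of $\mf q$ are those with $\beta(\eta)\geq0$.
The roots of $\mf p$ are those with $\beta(\zeta)\geq0$, for some real element
$\zeta$ of the Cartan subalgebra. Put
$$\Phi=\{\beta:\ \beta(\eta)>0,\ \beta(\zeta)>0\},\qquad
\mf t^\pm=\bigoplus_{\beta\in\Phi}\mf g_{\pm\beta}.$$
Then $T^*=(\mb p+\mb q)^\perp$ is associated to $\mf t^+$. We have
$T^*\subset\mb g^{\geq1}$, since $T^*$ is semistable of slope $1$. Also
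$\mb g^{\geq-1}\to T$ is onto, by Lemma \ref{theta}. Hence
\begin{equation}\label{one}
\beta(\eta)=1\quad\text{for all }\beta\in\Phi.
\end{equation}
In particular $\mf t^+$ and $\mf t^-$ are abelian.

Let $P'\subset L$ be the stabilizer of $\mf t^+$. It contains $P\cap L$, so it is
parabolic. Write $\mf p'=\mf m\oplus\mf n$, with $\mf m$ the Levi factor
containing the Cartan subalgebra and $\mf n$ the nilradical. The bundle
$\mb l/\mb p'$ embeds in ${\rm Hom}(T^*,\gr^1\mb g/T^*)$, which is semistable of
degree zero. It is also a quotient of $V=\mb q/(\mb p\cap\mb q)$. So it is
semistable of degree zero, and framed. Its dual $\mb n$ is framed too, and acts on
$T^*$ by nilpotent endomorphisms. Lemma \ref{bochner} gives $[\mf n,\mf t^+]=0$.

It follows that the difference of two elements of $\Phi$ is never a root of
$\mf n$. Hence $[\mf t^+,\mf t^-]\subset\mf m$, and
$$\mf t^-\oplus[\mf t^+,\mf t^-]\oplus\mf t^+$$
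is a semisimple algebra with a grading of depth one, normalized by $\mf m$. Its
simple ideals give decompositions $\mf t^\pm=\bigoplus\mf t_j^\pm$ and
$T=\bigoplus T_j$. Each ideal corresponds to an irreducible compact Hermitian
symmetric space. If that space has rank at least two, then $T_j$ is of kind (I).
It remains to decompose $T_j$ when the space is $\mathbb P^r$ with $r\geq2$.

\smallskip
\emph{Step 2.} Fix such a $j$. Let $\mf s\simeq\mf{sl}_r$ be the derived algebra
of $[\mf t_j^+,\mf t_j^-]$. It is an ideal of $\mf m$, and the associated bundle
is the bundle $\End_0T_j$ of traceless endomorphisms. By Lemma \ref{roots}, the
composition factors of $\mf l/\mf p'$ give framed bundles. If $\mf s$ acted
nontrivially on one of them, $\End_0T_j$ would be a degree zero subbundle of a
framed bundle. It would then be framed, contradicting the commutativity in Lemma
\ref{bochner}. So $\mf s$ is an ideal of $\mf l$. Write $\mf l=\mf s\oplus\mf c$,
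where $\mf c$ is its centralizer, and let ${\rm pr}:\mf g\to\mf s$ be the
orthogonal projection.

For $z$ in the enveloping algebra $\mathcal U(\mb c)$, define $\phi_z:T\to T_j$ by
$$\langle\xi,\phi_zu\rangle=\langle z\cdot\xi,\theta u\rangle,\qquad
\xi\in T_j^*\subset\gr^1\mb g.$$
When $z$ is a product of $\mb c$-components of elements of $\mf a$, this is an
invariant holomorphic endomorphism of $T$. These components generically span
$\mb c$ modulo $\mb c\cap\mb p'$, and $\mb c\cap\mb p'$ acts on $T_j^*$ by
scalars. By the Poincar\'e--Birkhoff--Witt theorem, these particular $\phi_z$
generically span all the others.

A local basic section $e$ of the $R$-bundle defines a connection
${\rm pr}(e^*\omega)$ on $\mathbb P(T_j)$. We claim that a change of $e$ alters
it, modulo scalars, by a sum of tensors
\begin{equation}\label{amb2}
(u,v)\longmapsto\xi(v)\,\phi_z(u),\qquad\xi\in T_j^*.
\end{equation}
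We have $R=(P\cap L)\ltimes(P\cap U)$, and a change in $P\cap L$ leaves the
connection unchanged. Along a family $e\exp(t\Upsilon)$, with $\Upsilon$ valued in
$\mf p\cap\mf u$, its derivative is $u\mapsto-{\rm pr}[\Upsilon,\theta u]$. By
linearity we may take $\Upsilon\in\mf g_\beta$, with $\beta(\eta)>0$ and
$\beta(\zeta)\geq0$. For $y\in\mf s$,
\begin{equation}\label{pair}
\langle{\rm pr}[\Upsilon,\theta u],y\rangle=\langle[y,\Upsilon],\theta u\rangle.
\end{equation}
If this is not identically zero, then $\beta(\eta)\leq1$, and $\mf g_\beta$ does
not commute with $\mf t_j^+\oplus\mf t_j^-$. By \eqref{one}, $\beta+\gamma$ is not
a root for $\gamma\in\Phi$. So $\gamma-\beta$ is a root or zero for some root
$\gamma$ of $\mf t_j^+$. If $\beta(\zeta)>0$, then $\beta(\eta)=1$ by \eqref{one}.
If $\beta(\zeta)=0$, then $(\gamma-\beta)(\zeta)>0$ and
$0\leq(\gamma-\beta)(\eta)<1$, so \eqref{one} again forces $\beta(\eta)=1$.

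Thus $\gamma-\beta$ is a root of $\mf l$ or zero, and
$\Upsilon\in\mathcal U(\mf l)\mf t_j^+=\mathcal U(\mf c)\mf t_j^+$. For
$\Upsilon=z\cdot\xi$, formula \eqref{pair} gives
${\rm pr}[\Upsilon,\theta u]={\rm pr}[\xi,\phi_zu]$. Computing in
$\mf{sl}_{r+1}$, this acts on $v\in T_j$, modulo scalars, as a constant multiple
of $\xi(v)\phi_zu$. This proves the claim.

\smallskip
\emph{Step 3.} The tensors \eqref{amb2} vanish for $u\in\cG$. So along $\cG$ the
connection is independent of $e$. Its difference with the Bott connection is a
morphism $V\to\End_0T_j$. Evaluating it on $\mf a$ gives more invariant
holomorphic endomorphisms.

By Lemma \ref{bochner}, these endomorphisms and the particular $\phi_z$ above
commute with each other and with the projection onto $T_j$, and they are
diagonalizable with constant eigenvalues. Let $T_j=\bigoplus T_\lambda$ be their
joint eigenbundles. The $p_\lambda$ are polynomials in these endomorphisms, so
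they are holomorphic on $X^\circ$. By density, every $\phi_z$ and the image of
$V\to\End_0T_j$ lie in the span of the $p_\lambda$.

Lift the connection on $\mathbb P(T_j)$ locally to $T_j$, and project it to
$T_\lambda$. After adding a scalar $1$-form, the result extends the Bott
connection. By \eqref{amb2} it is well defined modulo \eqref{amb}. Its class
involves no choice, so it is invariant.
\end{proof}

\begin{proposition}\label{unif}
The orbifold $(B,\Delta)$ is a quotient $\DD/\Lambda$ of a bounded symmetric
domain by a discrete group. Moreover $\DD=\prod\DD_\lambda$, the group $\Lambda$
preserves the factors, and $T_\lambda$ is tangent to $\DD_\lambda$.
\end{proposition}

\begin{proof}
This is classical for $b=1$. For $b\geq2$ we use the theorem of Graf and Patel
\cite[Theorem 1.2]{GP1}, which extends those of Simpson and of \cite{CGG}. It
concerns a projective klt pair with standard coefficients and $K_B+\Delta$ ample.
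Let $\mf h=\mf h_{-1}\oplus\mf h_0\oplus\mf h_1$ be the graded complex Lie algebra
of a bounded symmetric domain $\DD$. Suppose that the tangent bundle of
$B^{\rm orb}$ is associated to a principal $H_0$-bundle and to $\mf h_{-1}$, and
that the bundle $\mb h$ satisfies $c_2(\mb h)\cdot(K_B+\Delta)^{b-2}=0$. Then the
orbifold universal cover of $(B,\Delta)$ is $\DD$.

The structures of Proposition \ref{split} are invariant, so they descend to
rational structures on $B$. They are holomorphic in the orbifold charts in
codimension one, thanks to the $D_\Gamma$. They are sections of bundles with affine
fibers, so they extend to $B^{\rm orb}$ by Hartogs' theorem. By Lemma
\ref{bochner}, the decomposition of $T$ is a local product structure.

We take $\mf h=\bigoplus\mf h_\lambda$. For kind (I), $\mf h_\lambda$ is the
algebra of the corresponding symmetric space. Otherwise it is $\mf{sl}_{r+1}$ with
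$r=\rk T_\lambda$, so that $\mb h_\lambda=\End_0(\mathcal O\oplus T_\lambda)$. The
Chern number is computed on a general complete intersection surface, which is a
compact suborbifold of $B^{\rm orb}$. As $c_1(\mb h_\lambda)=0$, it suffices to
prove that $c_2(\mb h_\lambda)=0$ in $H^2(B^{\rm orb},\Omega^2)$.

For kind (I), the reduction is locally determined by the tensor
$T_\lambda\otimes T_\lambda^*\otimes T_\lambda\to T_\lambda$ given by the double
bracket. This tensor is parallel by Lemma \ref{bochner}. So the structure is
locally pulled back from the factor tangent to $T_\lambda$. Its canonical Cartan
connection \cite[\S3.1]{CS} gives a holomorphic connection on a filtered bundle
whose graded bundle is $\mb h_\lambda$. Hence $c_2(\mb h_\lambda)=0$.

In the other cases, let ${\rm at}$ be the Atiyah class of $T_\lambda$. The Atiyah
class of a tangent bundle is symmetric and respects direct summands. So ${\rm at}$
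comes from $H^1({\rm Sym}^2T_\lambda^*\otimes T_\lambda)$. For $r=1$ this gives
$c_1(T_\lambda)^2=0$, as required. For $r\geq2$, the class ${\rm at}$ has the form
\eqref{amb}, with $\xi'\in H^1(T^*)$ and $\xi\in H^1(T_\lambda^*)$. Symmetry
forces $\xi'=\xi$. The usual computation for projective connections then gives
$$\tr({\rm at})=(r+1)\xi,\qquad \tr({\rm at}^2)=(r+1)\xi^2.$$
So $(r+1)\tr({\rm at}^2)=(\tr{\rm at})^2$, which means that
$c_2(\mb h_\lambda)=0$.

Thus $(B,\Delta)=\DD/\Lambda$. On this compact orbifold the $p_\lambda$ are
parallel for the Bergman metric, by the classical Bochner formula. This gives the
product decomposition.
\end{proof}

\section{Monodromy and flatness}\label{s5}

In this section we prove Theorem \ref{main}, and then deduce Theorem \ref{model}
and the two corollaries.

Let $X^*\subset X$ be the Zariski open set where $f$ is holomorphic and takes
values in the locus over which $\Lambda$ acts freely. There $f$ lifts to a
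multivalued holomorphic map $g:X^*\to\DD$. We shall prove that $g$ has no
monodromy around any divisor of $X$.

\begin{lemma}\label{curves}
Let $M$ be a polydisc with first coordinate $z$, and let $M'$ be a manifold.
Suppose that both carry holomorphic Cartan geometries modeled on the same
irreducible compact Hermitian symmetric space. Let $g$ be a holomorphic map to
$M'$ from the cover of $M$ defined by $z^{1/m}$. If $g$ is a local isomorphism of
Cartan geometries for $z\neq0$, then $g$ is single valued on $M$.
\end{lemma}

\begin{proof}
We use the distinguished curves of minimal type \cite[\S5.3]{CS}. Embed the model
$G_1/P_1$ minimally. The lines through the base point form one $P_1$-orbit, and
their directions span the tangent space. Let $R_1\subset G_1$ be the stabilizer of
one of them. The quotient of the Cartan bundle by $P_1\cap R_1$ is a closed
submanifold of $\mathbb P(TM)$. The inverse image of ${\rm Lie}(R_1)$ under the
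Cartan connection defines a nonsingular foliation by curves on this submanifold.
Its leaves are the tangent lifts of their projections. Since $R_1$ acts on the
line through ${\rm PGL}_2$, each leaf has a projective structure. The same holds
for $M'$.

Let $C$ be a leaf whose projection crosses $\{z=0\}$ transversally, parametrized
by $z$. The tangent lift of its image under $g$ is holomorphic in $z^{1/m}$, also
at $z=0$, because $\mathbb P(TM')$ has projective fibers. So this lift lies in the
germ of one leaf $C'$. For $z\neq0$, the map $C\to C'$ preserves the projective
structures. A projective coordinate on $C'$ is therefore a M\"obius function of a
projective coordinate on $C$, hence a single valued function of $z$. These curves
sweep out an open set, so $g$ is single valued.
\end{proof}

\begin{lemma}\label{local}
Suppose that $g$ has nontrivial monodromy around a prime divisor $D$. Then there
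is $\lambda$ with $\rk T_\lambda=1$ such that $D$ dominates a divisor
$\Gamma\subset B$ which is the image of
$\{{\rm point}\}\times\prod_{\nu\neq\lambda}\DD_\nu$.
\end{lemma}

\begin{proof}
The divisor $D$ is vertical. Near a general point of $D$, the map $f$ is
holomorphic and factors through a local leaf space $M$ of $\cG$, in which $D$ is
given by $z=0$. Stabilizers in $\Lambda$ are finite, so $g$ is holomorphic in some
root $z^{1/m}$ and in the other coordinates. We may assume that it is a local
biholomorphism for $z\neq0$.

The structures of Proposition \ref{split} are holomorphic on $M$, including along
$\{z=0\}$. So $M=\prod M_\lambda$ and $g=(g_\lambda)$, where $g_\lambda$ depends
locally only on the factor $M_\lambda$. Choose $\lambda$ such that the monodromy
acts nontrivially on $\DD_\lambda$. Then $\{z=0\}$ is tangent to $T_\nu$ for all
$\nu\neq\lambda$. Otherwise we could draw loops around it in an open set of leaves
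of $T_\nu$. As $g_\lambda$ is constant on these loops, the monodromy would fix an
open subset of $\DD_\lambda$.

So $\{z=0\}$ is pulled back from $M_\lambda$, and the other $g_\nu$ are single
valued. If $\rk T_\lambda\geq2$, restrict $g$ to a general slice
$M_\lambda\times\{{\rm point}\}$. This slice and the corresponding slice of $\DD$
carry a structure of kind (I), or a projective connection obtained by symmetrizing
a structure of kind (II). Both define canonical Cartan geometries \cite{CS}, which
$g_\lambda$ preserves. This contradicts Lemma \ref{curves}. Hence
$\rk T_\lambda=1$, and the description of $\Gamma$ follows.
\end{proof}

Let $D$ and $\Gamma$ be as in Lemma \ref{local}. Near a general point, $\Gamma$
has an equation $y=t^{m_\Gamma}$, where $t$ is a coordinate on the disc
$\DD_\lambda$. Let $e$ be the multiplicity of $D$ in $f^*\Gamma$. Near a general
point of $D$, and for a suitable equation $z$ of $D$, we have
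\begin{equation}\label{exponent}
t\circ g=z^{e/m_\Gamma},\qquad e\geq m_\Gamma,
\end{equation}
the inequality coming from Proposition \ref{general}.

\begin{lemma}\label{holo}
The map $f:X\to B$ is holomorphic.
\end{lemma}

\begin{proof}
The Bergman metric has nonpositive bisectional curvature. So $u\mapsto|dg(u)|$ is
a plurisubharmonic function on the tangent bundle of $X^*$. It is locally bounded
over a big open subset of $X$. Indeed, the bounded map $g$ extends across the
divisors with trivial monodromy, and \eqref{exponent} applies to the others. Hence
this function extends plurisubharmonically to $TX$, and it is locally bounded
there. So $f$ is Lipschitz for the quotient distance on $B$. It extends
continuously to $X$, hence holomorphically.
\end{proof}

\begin{lemma}\label{mult}
Let $\Gamma$ be as in Lemma \ref{local}. All components of $f^*\Gamma$ which
dominate $\Gamma$ have the same multiplicity.
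\end{lemma}

\begin{proof}
The fibers of $f$ are connected, because $B$ is normal and $k$ is algebraically
closed in the function field of $X$. So it suffices to compare the components
through one point $x$ of the fiber over a general point of $\Gamma$. This point
need not belong to $X^\circ$.

A principal bundle with affine algebraic structure group and with a holomorphic
connection extends across analytic subsets of codimension at least two
\cite{BH,Bi}. So $(E_G,\nabla)$ extends to $X$, and $\psi$ extends
meromorphically.

We first show that $\psi$ is holomorphic at $x$. Choose a smooth modification
$\pi:X'\to X$ on which $\psi$ is holomorphic and the components of
$(f\pi)^{-1}(\Gamma)$ are smooth. Over a general point of $\Gamma$, they map
submersively to $\Gamma$. The form $D\psi$ vanishes on the general fibers of
$f\pi$. Near a general point of a component, this map reads
$(z_1^e,z_2,\dots,z_b)$. So, by continuity, $D\psi$ vanishes on the fibers of each
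component over $\Gamma$. Hence it vanishes on the smooth part of $\pi^{-1}(x)$,
where it is the ordinary differential. Thus $\psi$ is constant on the connected
set $\pi^{-1}(x)$, and it is holomorphic at $x$.

Near $x$ write $f^*y=\prod u_i^{e_i}$, with distinct irreducible germs $u_i$. Put
$$\xi=\Big(\prod u_i\Big)\sum e_i\frac{du_i}{u_i}.$$
This holomorphic $1$-form vanishes on no divisor near $x$, and it generates
$T_\lambda^*$ over $X^\circ$. Through $N^*\subset\mb g$ it defines a section $s$
of $\mb g$, which extends over $x$. Apply $\theta$ to the dual generator of
$T_\lambda$. Since $\mb g/\mb q$ is a vector bundle near $x$, the result extends
over $x$, and it lifts to a holomorphic section $a$ of $\mb g$. By Lemma
\ref{theta}, $\langle s,a\rangle=\xi(\bar a)=1$.

Consider $\rho=d\xi-\langle\nabla s,a\rangle\wedge\xi$. Writing $s$ locally on
$X^\circ$ as a function times a basic section, we see that $\rho$ is a section of
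$\bigwedge^2N^*$. As $\xi\wedge\rho=0$, we get $\rho=\xi\wedge i_{\bar a}\rho$.
The $1$-form $i_{\bar a}\rho$ is holomorphic on $X^\circ$ near $x$, so it extends.
Therefore $d\xi=\vartheta\wedge\xi$, for a $1$-form $\vartheta$ which is
holomorphic at $x$.

The form $\prod u_i^{e_i-1}\,\xi=d(f^*y)$ is closed. It follows that
$$\Big(\prod u_i\Big)\Big(\vartheta+\sum(e_i-1)\frac{du_i}{u_i}\Big)=h\,\xi$$
for a function $h$, which is holomorphic because $\xi$ vanishes on no divisor. On
$\{u_i=0\}$ this identity gives $h=1-1/e_i$. Evaluating at $x$ shows that the
$e_i$ are all equal.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{main}}]
We keep the minimal non-flat geometry fixed in Section \ref{s3}. Suppose that $g$
has nontrivial monodromy around a divisor $D$. By Lemma \ref{local}, Lemma
\ref{mult} and Proposition \ref{general}(3), we have $e=m_\Gamma$ in
\eqref{exponent}. So this monodromy is trivial after all.

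As $X$ is simply connected, $\pi_1(X^*)$ is normally generated by loops around
divisors. Hence $g$ is a single valued bounded holomorphic map on $X^*$. It
extends to $X$ and is constant, while $b>0$: a contradiction.

Thus every transverse geometry as in the theorem is flat. The submersion
$\sigma:X^\circ\to G/P$ defines $\cF$, and it extends meromorphically to $X$.
\end{proof}

\begin{theorem}\label{model}
A compact connected complex manifold with finite fundamental group which carries a
holomorphic parabolic geometry is isomorphic to the model $G/P$, with its flat
geometry.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to the foliation by points on the universal cover
$\widetilde X$. The developing map $\widetilde X\to G/P$ is a local
biholomorphism between compact manifolds, with simply connected target. So it is
an isomorphism. The degree of $\widetilde X\to X$ divides
$\chi(G/P,\mathcal O)=1$.
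\end{proof}

In the two remaining proofs we may assume $X$ simply connected, by the last
sentence of the previous proof.

\begin{proof}[{Proof of Corollary \ref{cor1}}]
The group $H$ is reductive, and $n\geq2$. We use the classification of Cartan and
Kobayashi--Nagano \cite{KN}. An irreducible linear Lie algebra with nonzero first
prolongation belongs to one of the four excluded groups, or is the linear isotropy
algebra of an irreducible compact Hermitian symmetric space of rank at least two.
In the latter case, an $H$-structure defines a canonical parabolic geometry
\cite[\S3.1]{CS}, and Theorem \ref{model} applies.

Suppose that the first prolongation is zero. Choose an $H$-invariant complement to
the image of the Spencer map in the space of torsion tensors. There is a unique
holomorphic $H$-connection with torsion in this complement. Its symmetrization
defines a Cartan geometry modeled on $\mathbb P^n$, so $X\simeq\mathbb P^n$ by
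Theorem \ref{model}. But $T\mathbb P^n$ has no holomorphic connection, since its
degree on a line is nonzero.
\end{proof}

\begin{proof}[{Proof of Corollary \ref{cor2}}]
The three structures define canonical parabolic geometries \cite[Chapter 4]{CS}.
Their models are respectively the quadric, a Grassmannian, and the five
dimensional quadric viewed as a flag manifold of $G_2$. So the corollary follows
from Theorem \ref{model}.
\end{proof}

\end{document}
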